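\documentclass{article}
\usepackage{amsmath,amssymb,latexsym}
\newtheorem{thm}{Theorem}[section]
\newtheorem{la}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{Number}[thm]{\!\!}
\newenvironment{numba}{\begin{Number}\rm}{\end{Number}}
\newenvironment{proof}{{\noindent\bf Proof.}}%
{\nopagebreak\hspace*{\fill}$\Box$\medskip\par}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cg}{{\mathfrak g}}
\newcommand{\ch}{{\mathfrak h}}
\newcommand{\cv}{{\mathfrak v}}
\newcommand{\ve}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\mto}{\mapsto}
\newcommand{\wb}{\overline}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Repart}{Re}
\DeclareMathOperator{\Impart}{Im}
\DeclareMathOperator{\GL}{GL}
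\DeclareMathOperator{\SO}{SO}
\begin{document}
\begin{center}
{\bf\Large Automatic continuity for real analytic\\[1.5mm]
diffeomorphism groups of manifolds\\[1.5mm]
with a circle action}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{abstract}
\noindent
Let $M$ be a closed, connected, real analytic manifold with a non-trivial
analytic circle action, for example a sphere or a torus. Let $G$ be the
identity component of its group of real analytic diffeomorphisms.
We prove that every homomorphism from $G$ to a $\sigma$-compact topological
group is continuous. It follows that every homomorphism from $G$ to the
smooth or analytic diffeomorphism group of a closed manifold $N$ is
continuous, and that $G$ has no non-trivial $C^1$-action on $N$ if
$\dim N<\dim M$. For these manifolds $M$, this gives the analytic counterpart
of Hurtado's continuity theorem and answers the analytic form of a question
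of Ghys. Fragmentation is replaced by a factorization into commutators with
periodic rotations, which holds on a complex neighbourhood of $M$ independent
of the period.
\end{abstract}
{\bf Classification:} 58D05 (primary); 22E65, 32C05, 54H11, 57S05.

\section*{Introduction and statement of main results}
We ask to what extent the abstract group of real analytic diffeomorphisms
of a manifold determines its own topology and its actions on other manifolds.
Throughout, $M$ and $N$ are compact, connected, real analytic manifolds
without boundary, of positive dimension. We write $\Diff^\omega_0(M)$ for the
identity component of the Lie group $\Diff^\omega(M)$ of \cite{KaM,DaS};
its topology is described in~\ref{topo}.\\[3mm]
{\bf The smooth case.}
Ghys \cite{Ghy} asked whether a non-trivial homomorphism
$\Diff^\infty_0(M)\to\Diff^\infty_0(N)$ forces $\dim M\leq\dim N$.
Mann \cite{Ma1} proved this for one-dimensional~$N$. Hurtado \cite{Hur}
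proved it in general, by showing that all such homomorphisms are continuous.
He also classified them when the dimensions agree. Chen and Mann \cite{CaM}
went on to describe the orbits of such actions. They also treated
homeomorphism groups, for which automatic continuity had been established
in~\cite{Ma2}.\\[3mm]
{\bf The analytic problem.}
These continuity proofs cut transformations into pieces with small support and
place infinitely many pieces in disjoint balls. In \cite{Hur}, this happens
through a theorem of Militon \cite{Mil}, which builds on \cite{CaF,Avi}.
The method is unavailable for $\Diff^\omega_0(M)$, since an analytic
diffeomorphism which fixes a ball pointwise is the identity. To our knowledge,
the analogue of Hurtado's continuity theorem was not known for any~$M$, not
even for the circle.

We prove it for every $M$ which admits a non-trivial real analytic action of
the circle. The action may have fixed points and arbitrary isotropy groups.
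Examples are spheres, tori, projective spaces, all homogeneous spaces of
compact connected Lie groups, and all products $M'\times S^1$.\\[3mm]
{\bf Results concerning actions on manifolds.}\\[2mm]
{\bf Theorem A.}
\emph{Assume that $M$ admits a non-trivial real analytic circle action.
Let $\alpha\in\N\cup\{\infty,\omega\}$ and let
$\rho\colon\Diff^\omega_0(M)\to\Diff^\alpha(N)$ be a homomorphism of abstract
groups.}
\begin{itemize}
\item[\rm(a)]
\emph{If $\alpha\in\{\infty,\omega\}$, then $\rho$ is continuous. If $\alpha$
is finite, then $\rho$ is continuous for the $C^{\alpha-1}$-topology on the
target.}
\item[\rm(b)]
\emph{If $\rho$ is non-trivial, then $\dim M\leq\dim N$.}
\item[\rm(c)]
\emph{If $\rho$ is non-trivial and $\dim M=\dim N$, then there is a finite
covering $\varpi\colon N\to M$ which is a local $C^\alpha$-diffeomorphism and
satisfies $\varpi\circ\rho(g)=g\circ\varpi$ for all~$g$.}
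\end{itemize}
{\bf The main result: automatic continuity.}
Part (a) comes from a statement in which the target has no geometric
structure.\\[3mm]
{\bf Theorem B.}
\emph{If $M$ admits a non-trivial real analytic circle action, then every
homomorphism from $\Diff^\omega_0(M)$ to a $\sigma$-compact Hausdorff
topological group is continuous.}\\[3mm]
The group $\Diff^\omega_0(M)$ is itself $\sigma$-compact. Its topology can
therefore be read off from the abstract group: it is the finest
$\sigma$-compact Hausdorff group topology. Theorem~B also shows that every
action by bi-Lipschitz homeomorphisms of a compact metric space is continuous.
Finite-dimensional groups behave differently. The circle has discontinuous
characters, and field automorphisms of $\C$ yield discontinuous embeddings
$\SO_3(\R)\to\SO_3(\C)$.

The first step towards Theorem~B is a boundedness property. A \emph{length
function} on a group is a map $\ell$ to $[0,\infty[$ with
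$\ell(gh)\leq\ell(g)+\ell(h)$ and $\ell(g^{-1})=\ell(g)$. No measurability is
assumed.\\[3mm]
{\bf Theorem C.}
\emph{If $M$ admits a non-trivial real analytic circle action, then every
length function on $\Diff^\omega_0(M)$ is bounded on compact sets.}\\[3mm]
{\bf Methods.}
Let $(R^\theta)$, $\theta\in\T:=\R/2\pi\Z$, be the circle action, made
effective by dividing out its kernel. Put $[a,u]:=aua^{-1}u^{-1}$.
In place of disjoint balls, we use the centralizers of the rotations
$a_\nu:=R^{2\pi/2^\nu}$. If $u_\nu$ commutes with $a_\nu$ for each~$\nu$, then
\[
[a_{\nu+1},\,u_\nu u_{\nu+1}u_{\nu+2}\cdots]=[a_{\nu+1},u_\nu].
\]
Thus a single infinite product stores all of these commutators. To ensure
convergence, we need the $u_\nu$ to extend to one complex neighbourhood
of~$M$. The essential point of the next theorem is therefore that $U$ and $Q$
do not depend on~$q$.\\[3mm]
{\bf Theorem D.}
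\emph{Let $(R^\theta)$ be an effective real analytic circle action on $M$ and
let $g_i\to\id$ in $G:=\Diff^\omega_0(M)$. There exist a neighbourhood $U$ of
$M$ in a complexification and a compact set $Q\sub G$ with the following
property. For each $q\in\N$, there are $m\in\N$ and $k_1,\ldots,k_m\in Q$ such
that}
\[
g_i=\prod_{j=1}^m k_j\,[R^{\pi/q},u_{ij}]\,k_j^{-1}
\quad\mbox{\emph{for all large $i$,}}
\]
\emph{where the $u_{ij}\in G$ commute with $R^{2\pi/q}$, extend
holomorphically to~$U$, and tend to the identity uniformly on $U$ as
$i\to\infty$.}\\[3mm]
To prove it, we consider diffeomorphisms which are holomorphic on a tube
around~$M$. For each boundary point of the tube, we find a conjugate circle
action which moves the tube away from that point (Section~\ref{secgeo}).
Multiplication by one commutator then removes the singularities near the point
(Section~\ref{secbump}). After finitely many steps the diffeomorphism extends
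to a larger tube, and what remains is a Fredholm problem
(Section~\ref{secD}).

Several ingredients are borrowed. We enlarge the tube by Grauert's method of
bumps \cite{Gra}, and the iteration in Lemma~\ref{newton} is modelled on
Forstneri\v{c}'s splitting lemma \cite[Theorem~4.1]{For}. Infinite products as
above go back to Anosov and Katok \cite{AaK}. The diagonal arguments of
Section~\ref{secBC} follow a pattern familiar from \cite{RaS}, and compact
groups of limits were used in \cite{Hur}. Our computations with ideals and
subalgebras of vector fields are of the kind developed by Grabowski
\cite{Grb}. For Theorem~A\,(b) and (c), we use Gl\"{o}ckner's theorem
\cite{Glo} on flows of analytic vector fields which are integrable in
time.\\[3mm]
{\bf General context.}
Circle actions also underlie the classical results on the algebraic structure
of $\Diff^\omega_0(M)$. Herman \cite{Her} proved simplicity for tori. Tsuboi
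\cite{Tsu} proved perfectness for manifolds with free or certain semi-free
circle actions, and for all manifolds of dimension two or three with a circle
action. We do not settle the case of manifolds without a circle action, such
as orientable surfaces of genus at least two. For those, we obtain the
dimension inequality only for continuous actions (Proposition~\ref{stab}).

\section{Preliminaries and notation}
We put $n:=\dim M$ and $G:=\Diff_0^\omega(M)$, and let $\cg$ be the Lie
algebra of real analytic vector fields on~$M$. The time-one map of a vector
field $X$ is $\exp(X)$. The letter $C$ denotes constants which may change from
line to line. We fix an effective analytic circle action $(R^\theta)$. By the
principal orbit theorem, it has a free orbit.

\begin{numba}
There is an analytic embedding $f$ of $M$ in a Euclidean space \cite{Gra}.
Its Fourier components
$f_j:=\frac1{2\pi}\int_\T e^{-ij\theta}f\circ R^\theta\,d\theta$ are analytic,
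and $\sum_{|j|\leq J}f_j\to f$ in~$C^1$. Hence $(f_j)_{|j|\leq J}$ is an
equivariant embedding for large~$J$. We may thus assume that $M\sub\R^d$ and
$R^\theta\in\SO_d(\R)$.
\end{numba}

\begin{numba}\label{tubes}
The nearest point projection onto $M$ extends to a holomorphic map $\Pi$ on a
neighbourhood of $M$ in~$\C^d$. Near $M$ we have $\Pi\circ\Pi=\Pi$, so the
fixed points of $\Pi$ form a complex submanifold of dimension~$n$. At a fixed
point $z=x+iy$, the derivative $D\Pi(z)$ is a projection onto the tangent
space, and Taylor's formula gives
\begin{equation}\label{taylor}
x=\Pi(x)+O(|y|^2),\qquad y=D\Pi(x)y+O(|y|^3).
\end{equation}
For small $r_0$, the fixed points near $M$ with $|y|<r_0$ therefore form a
closed complex submanifold $M^*$ of the convex domain $\{|\Impart z|<r_0\}$.
It is Stein, is invariant under the rotations and under complex conjugation,
and meets $\R^d$ in~$M$. Put
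\[
\phi(z):=|\Impart z|^2,\qquad U_r:=\{z\in M^*\colon\phi(z)<r^2\}.
\]
The tubes $U_r$ with $r<r_0$ form a basis of relatively compact neighbourhoods
of~$M$. By (\ref{taylor}), the derivative of $\phi$ along $D\Pi(z)(iy)$ is
$2|y|^2+O(|y|^3)$. So we may assume that $\phi$ has no critical points on
$M^*\setminus M$; then $M^*$ and all $U_r$ are connected. By Cartan's
Theorem~B, holomorphic functions on $U_r$ extend to $\{|\Impart z|<r\}$. They
are therefore locally uniform limits of polynomials. We fix
$r_1\in\,]0,r_0[$.
\end{numba}

\begin{numba}
For open $D\sub U_{r_1}$, let $\cH(D)$ be the complex Banach space of bounded
holomorphic vector fields on~$D$, with the supremum norm. All domains used
below contain $M$ and are invariant under conjugation. A map or vector field
is called \emph{real} if it commutes with conjugation. Then $\cH(D)$ is the
complexification of the space $\cH(D)_\R$ of real fields.

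The map $v\mto\Pi(z+v)$ from $T_zM^*$ to $M^*$ is biholomorphic near~$0$,
uniformly in $z\in\wb{U_{r_1}}$. Hence
\[
e(X)(z):=\Pi(z+X(z))
\]
identifies small fields $X\in\cH(D)$ with holomorphic maps $D\to M^*$ close to
the identity, and $\|X\|$ agrees with $\sup|e(X)-\id|$ up to a factor~$2$.
We say that $e(X)$ depends holomorphically on a parameter if $X$ does.
\end{numba}

\begin{numba}\label{topo}
The space $\cg$ is the Silva space obtained as the direct limit of the spaces
$\cH(U_r)_\R$. The map $X\mto e(X)$ parametrizes an identity neighbourhood in
the Lie group $\Diff^\omega(M)$, which is a locally closed subspace of the
Silva space $C^\omega(M,\R^d)$; cf.\ \cite{KaM,DaS}. Let $B_r(\delta)$ be the
set of all $g\in G$ with a holomorphic extension $U_r\to M^*$ such that
$\sup|g-\id|<\delta$. Call a sequence in $G$ \emph{$r$-null} if it eventually
lies in $B_{r'}(\delta)$, for all $r'<r$ and $\delta>0$.

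A Silva space carries the final topology for its Banach steps, and each
compact subset is compact in one step (see \cite{Flo}). Together with
Montel's theorem and Cauchy's estimates, this gives the following facts.
\begin{itemize}
\item[(a)]
$\Diff^\omega(M)$ is $\sigma$-compact and sequential, and its compact subsets
are metrizable.
\item[(b)]
A sequence tends to $\id$ if and only if it is $r$-null for some~$r$.
\item[(c)]
Given $r$, let $\delta$ be small. Then $B_r(\delta)$ is relatively compact
in~$G$, and it contains the restriction of each real holomorphic map
$g\colon U_r\to M^*$ with $\sup|g-\id|<\delta$.
\item[(d)]
The elements of a compact set $Q\sub G$ and their inverses extend to a common
tube, with bounded derivatives. So for each $s$ there is $t>0$ such that
conjugation by any $k\in Q$ takes $s$-null sequences to $t$-null sequences.
\end{itemize}
\end{numba}
For $0<\Delta\leq1$, we write $D'\sub_\Delta D$ if $D$ contains all points of
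$M^*$ at distance less than $\Delta$ from~$D'$.

\begin{la}\label{calc}
There is a constant $C$ with the following property. Let
$D'\sub_\Delta D\sub U_{r_1}$, $X\in\cH(D)$ and $Y\in\cH(D')$, with
$\eta:=\|X\|+\|Y\|<\Delta/C$. Then $e(X)\circ e(Y)$, $\exp(X)$ and a right
inverse $e(X)^{-1}$ of $e(X)$ are defined on~$D'$. They have the form
\[
e(X+Y+F_1),\qquad e(X+F_2),\qquad e(-X+F_3),
\]
where $F_i\in\cH(D')$ is holomorphic in $(X,Y)$, is real if $X$ and $Y$ are,
and satisfies $\|F_i\|\leq C\eta^2/\Delta$.
\end{la}
\begin{proof}
Around $z\in D'$, use the coordinates $v\mto\Pi(z+v)$. The field $X$ is
defined on a coordinate ball of radius $c\Delta$, with $c$ independent of~$z$.
On the ball of half this radius, both $X$ and $e(X)-\id$ have derivatives of
size $O(\eta/\Delta)$. The first two assertions now follow from Taylor's
formula and Picard iteration. The third follows from the contraction
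principle. The resulting fields are bounded and pointwise holomorphic in
$(X,Y)$, hence holomorphic with values in $\cH(D')$.
\end{proof}
In particular, the $r$-null sequences form a group under termwise
multiplication. This group is normalized by the rotations.

\begin{la}\label{infprod}
Let $D'\sub_\Delta D\sub U_{r_1}$. Let $f_i\colon D\to M^*$ be holomorphic,
with $\sup|f_i-\id|\leq\ve_i$ and $\sum_i\ve_i<\Delta/2$. Then
$f_i\circ\cdots\circ f_0$ and $f_0\circ\cdots\circ f_i$ converge uniformly
on~$D'$. Consecutive terms differ by at most $C\ve_i$, and the limits are
within $\sum_i\ve_i$ of the identity.
\end{la}
\begin{proof}
All compositions are defined on the $\Delta/2$-neighbourhood of $D'$ and move
points by at most $\sum_i\ve_i$. The estimate is clear for the first sequence.
For the second, apply Cauchy's estimates to $f_0\circ\cdots\circ f_{i-1}$.
\end{proof}

\begin{la}\label{alg}
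Let $\cv$ be the Lie algebra of all real analytic, or all holomorphic, vector
fields on a manifold, and let $\ch\sub\cv$ be a vector subspace. If $Y\in\cv$
and a function $f$ of the same class satisfy $[Y,\cv]+[fY,\cv]\sub\ch$, then
$Y(f)^2\,\cv\sub\ch$.
\end{la}
\begin{proof}
For each $X\in\cv$, the space $\ch$ contains
$[Y,fX]-[fY,X]=Y(f)X+X(f)Y$. Taking $X=gY$ shows that $gY(f)Y\in\ch$ for all
functions~$g$. Replacing $X$ with $Y(f)X$, we conclude that
$Y(f)^2X\in\ch$.
\end{proof}

\section{Geometric preparations for Theorem~D}\label{secgeo}
For $p=x+iy\in M^*\setminus M$, let $L_p:=x+i\R y$ be the real line through
$p$ and~$\bar p$. We construct circle actions for which every non-trivial
rotation moves the closed tube through $p$ off this point.

\begin{la}\label{model}
For each $x_*\in M$, there is a smooth diffeomorphism $k$, isotopic to the
identity, such that $b^\theta:=kR^\theta k^{-1}$ satisfies
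\[
|Db^\theta(x_*)v|^2=(2-\cos\theta)\,|v|^2\quad
\mbox{for all $\theta\in\T$ and $v\in T_{x_*}M$.}
\]
\end{la}
\begin{proof}
A first conjugation gives an action $(c^\theta)$ for which the orbit $\Gamma$
of $x_*$ is free. Let $g_0$ be the metric induced by $\R^d$ and let $g_1$ be a
$c$-invariant metric. Define a metric $g_2$ on $TM|_\Gamma$ as
$\lambda(2-\cos\theta)g_1$ at $c^\theta(x_*)$. Here $\lambda>0$ is chosen so
that $\Gamma$ has the same length for $g_0$ and~$g_2$. It suffices to find $h$
isotopic to the identity with $h(x_*)=x_*$ and $h^*g_0=g_2$ along~$\Gamma$,
for then $b^\theta:=hc^\theta h^{-1}$ is as required.

Sliding $\Gamma$ along itself, we find $h_1$ fixing $x_*$ such that
$g_3:=h_1^*g_0$ agrees with $g_2$ on $T\Gamma$. For each $g$ on the segment
from $g_3$ to $g_2$, there is a unique bundle isometry
$(TM|_\Gamma,g)\to(TM|_\Gamma,g_3)$ which is the identity on $T\Gamma$ and
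induces a $g_3$-symmetric positive map of $TM|_\Gamma/T\Gamma$. This path of
bundle maps is the derivative along $\Gamma$ of an isotopy fixing $\Gamma$
pointwise: integrate a time-dependent field which vanishes on $\Gamma$ and has
the required derivative there. If $h_2$ is the end of the isotopy, take
$h:=h_1h_2$.
\end{proof}

\begin{prop}\label{adapted}
There exist a compact set $Q_0\sub G$ and constants $K\geq2$ and
$r_2\in\,]0,r_1/(3K^2)[$ with the following properties.
\begin{itemize}
\item[\rm(a)]
For $k\in Q_0$, the maps $b^\theta:=kR^\theta k^{-1}$ extend holomorphically
to $U_{3Kr_2}$, and $|\Impart b^\theta(z)|\leq\frac K2|\Impart z|$ there.
\item[\rm(b)]
For each $r<r_2$ and $p\in\partial U_r$, there is $k\in Q_0$ such that
\[
\phi(b^\theta z)-\tfrac14\dist(b^\theta z,L_p)^2<r^2
\quad\mbox{for all $z\in\wb{U_r}$ and $\theta\in\T\setminus\{0\}$.}
\]
\end{itemize}
\end{prop}
\begin{proof}
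Fix $x_*\in M$ and let $P:=D\Pi(x_*)$, the orthogonal projection onto
$T_{x_*}M$.\\[1.5mm]
\emph{Step 1: A family of actions.}
Take $k_0$ as in Lemma~\ref{model}. The generator $V$ of $k_0R^\theta
k_0^{-1}$ does not vanish at~$x_*$. Choose coordinates $\xi$ centred at $x_*$
with $V=\partial_1$, and a smooth field $Y$ on $M$ which equals
$(\xi_1^2/2,\xi_1\xi_2,\ldots,\xi_1\xi_n)$ near~$x_*$. Put
$k_t:=\exp(tY)k_0$ and $b_t^\theta:=k_tR^\theta k_t^{-1}$. Near $x_*$, the
generator of $b_t$ is $V+t\sum_j\xi_j\partial_j+O(t^2)$.

For $z\in M$, let $A(t,\theta,z):=D(b_t^\theta\circ\Pi)(z)$ and
$S:=A^\top\!A$. By Taylor's formula in~$\theta$,
\begin{equation}\label{expand}
S(t,\theta,z)=S(t,0,z)+\sin\theta\;S_1(t,z)+(1-\cos\theta)\,S_2(t,\theta,z),
\end{equation}
where $S_1=\partial_\theta S|_{\theta=0}$ and $S_2$ is continuous.
Lemma~\ref{model} gives $S_1(0,x_*)=0$ and $S_2(0,\theta,x_*)=P$. The matrix
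$S_1$ represents the Lie derivative of the metric along the generator, so
$S_1(t,x_*)=2tP+O(t^2)$. For small $\tau>0$, the inequalities
\begin{equation}\label{open}
\|S_1(t,z)\|<\tfrac1{10},\quad \|S_2(t,\theta,z)-P\|<\tfrac14,\quad
\|S_1(\pm\tau,z)\mp2\tau P\|<\tau
\end{equation}
therefore hold at $z=x_*$, for all $|t|\leq\tau$ and all~$\theta$.

They persist under $C^\infty$-small changes of the family. Extend $t\mto k_t$
to a smooth path starting at the identity. Approximate $(t,x)\mto k_t(x)$ by a
polynomial map which is the identity at the initial time, and compose
with~$\Pi$. We may thus assume that $k_t(x)$ is analytic in $(t,x)$ and that
$\{k_t\colon|t|\leq\tau\}$ is a compact subset of~$G$.\\[1.5mm]
\emph{Step 2: Complexification.}
For $z=x+iy\in\C^d$ near~$M$, we have
\[
\Impart b_t^\theta(\Pi(z))=A(t,\theta,z)y,\qquad
A(t,\theta,z):=\int_0^1\Repart D(b_t^\theta\circ\Pi)(x+isy)\,ds.
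\]
This proves (a) for the family $(k_t)$. It also extends $S$, $S_1$ and $S_2$
to complex~$z$. Choose a ball $O\sub\C^d$ around $x_*$ on which (\ref{open})
holds and $S_1$ is $\Lambda$-Lipschitz in~$z$, for some~$\Lambda$. By
(\ref{taylor}), we may assume that $\langle Py,y\rangle\geq\frac34|y|^2$ on
$O\cap M^*$. Put $h_t(z):=\langle S_1(t,z)y,y\rangle$. Then (\ref{expand})
yields
\begin{equation}\label{lower}
\phi(b_t^\theta z)\geq\phi(z)+h_t(z)\sin\theta+|y|^2\sin^2(\theta/2)
\quad\mbox{for $z\in O\cap M^*$.}
\end{equation}
Moreover $h_t(\bar z)=h_t(z)$, and $h_{-\tau}<0<h_\tau$ on
$(O\cap M^*)\setminus M$.\\[1.5mm]
\emph{Step 3: The estimate.}
Let $p\in\partial U_r$ lie in the ball $O'$ concentric with $O$ of half the
radius. Choose $t$ with $h_t(p)=0$. We claim that (b) holds with $k=k_t$, once
$r$ is below a bound depending only on $O$, $K$ and~$\Lambda$.

If not, there are $z\in\wb{U_r}$ and $\theta\neq0$ such that
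$w=x+iy:=b_t^{-\theta}z$ satisfies
\[
\eta:=\phi(w)-r^2\geq\tfrac14\dist(w,L_p)^2.
\]
Then $r\leq|y|\leq Kr$. Replacing $p$ with $\bar p$ if necessary, we can write
$y=\frac\beta r\Impart p+y^\perp$ with $\beta\geq0$ and
$y^\perp\perp\Impart p$. As $|y^\perp|^2\leq\dist(w,L_p)^2\leq4\eta$, we get
\[
(\beta-r)^2\leq|\beta^2-r^2|=\big|\eta-|y^\perp|^2\big|\leq3\eta.
\]
Thus $|w-p|^2=\dist(w,L_p)^2+(\beta-r)^2\leq9\eta$. In particular, $w\in O$ for
small~$r$. If also $\Lambda Kr\leq\frac1{10}$, then
\[
|h_t(w)|=|h_t(w)-h_t(p)|\leq\Lambda|y|^2|w-p|+\tfrac2{10}|y|\,|w-p|
\leq\tfrac9{10}|y|\sqrt\eta.
\]
With $\zeta:=|y|\,|\sin(\theta/2)|>0$, inequality (\ref{lower}) at $w$ now
gives
\[
\phi(z)-r^2\geq\eta-\tfrac95\,\zeta\sqrt\eta+\zeta^2>0.
\]
This contradicts $z\in\wb{U_r}$, and the claim is proved.

Finitely many balls $O'$ cover $M$, and hence cover a tube. Let $Q_0$ be the
union of the corresponding families, let $K$ be the largest of their
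constants, and take $r_2$ small.
\end{proof}
By the identity theorem, $b^\theta\circ b^{\theta'}=b^{\theta+\theta'}$ holds
on $U_{2r_2}$.

\section{Analytic preparations for Theorem~D}\label{secbump}
In this section, $r<r_2$ and $q\in\N$ are fixed, and constants may depend on
them. Let $\Theta:=\{\pi l/q\colon 0<l<2q\}$.

\begin{numba}
For $p\in\partial U_r$, choose $(b^\theta)$ as in
Proposition~\ref{adapted}\,(b). Let $Z_\delta$ be the closed
$\delta$-neighbourhood of $L_p$ in $\C^d$, and put
\[
\sigma(z):=\max\big\{\phi(z)-\tfrac14\dist(z,Z_\delta)^2,\;\phi(z)/K^2\big\}.
\]
Since $\Theta$ is finite, we can choose $\delta=\delta(p)>0$ so small that
\begin{equation}\label{strict}
\sigma(b^\theta z)<r^2\quad\mbox{for all $z\in\wb{U_r}$ and $\theta\in\Theta$.}
\end{equation}
We have $\phi/K^2\leq\sigma\leq\phi$, and $\sigma=\phi$ on $Z_\delta$. The
function $\phi-|z|^2/2$ is pluriharmonic, and $|z|^2-\dist(z,Z_\delta)^2$ is
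convex, being a supremum of affine functions. Hence $\sigma-|z|^2/(2K^2)$ is
plurisubharmonic.

Choose $p_1,\ldots,p_m\in\partial U_r$ such that the sets
$\{\dist(\cdot,L_{p_j})<\delta(p_j)/2\}$ cover $\partial U_r$. Denote the
associated objects by $k_j$, $b_j^\theta$, $\delta_j$, $\sigma_j$, and put
$d_j:=\dist(\cdot,L_{p_j})$. Let $\beta_j\geq0$ be a smooth function of $d_j^2$
which is positive exactly where $d_j<\delta_j/2$.
\end{numba}

\begin{numba}\label{domains}
Put $\gamma_j:=\ve(\beta_1+\cdots+\beta_j)$ and $\gamma_0:=0$. For
$t\in I:=[r^2-\mu,r^2]$, define open subsets of $M^*$ by
\begin{eqnarray*}
A_j(t)&:=&\{\phi-\gamma_j<t\},\qquad D_j(t)\;:=\;\{\sigma_j-\gamma_{j-1}<t\},\\
E_j(t)&:=&\{z\in D_j(t)\colon b_j^{2\pi l/q}z\in D_j(t)\mbox{ for all $l\in\Z$}\}.
\end{eqnarray*}
We choose first $\ve>0$ and then $\mu>0$ so small that:
\begin{itemize}
\item[(i)]
each $\sigma_j-\gamma_j$ is plurisubharmonic, $U_{r/2}\sub A_j(t)\sub U_{2r}$
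and $D_j(t)\sub U_{2Kr}$;
\item[(ii)]
$b_j^\theta(A_m(r^2))\sub D_j(r^2-\mu)$ for all $j$ and all $\theta\in\Theta$;
\item[(iii)]
$\wb{U_r}\sub A_m(r^2-\mu)$.
\end{itemize}
Condition (ii) can be met by (\ref{strict}), and (iii) because
$\phi-\gamma_m<r^2$ on $\wb{U_r}$. Note that $A_0(r^2)=U_r$. By (ii),
\begin{equation}\label{inE}
A_{j-1}(t)\sub E_j(t)\quad\mbox{and}\quad b_j^{-\pi/q}(A_j(t))\sub E_j(t).
\end{equation}
The set $D_j(t)$ coincides with $A_{j-1}(t)$ where $d_j\leq\delta_j$, and
$A_j(t)$ coincides with $A_{j-1}(t)$ where $d_j\geq\delta_j/2$. Consequently,
\[
A_j(t)\cap D_j(t)=A_{j-1}(t),\qquad A_j(t)\cup D_j(t)=\{\sigma_j-\gamma_j<t\},
\]
and the union is Stein. All defining functions are Lipschitz near
$\wb{U_{2Kr}}$. So $F(t-\Delta)\sub_{\Delta/C}F(t)$ for each of the families
$F=A_j,D_j,E_j$.
\end{numba}

\begin{la}\label{linear}
Let $t-\Delta<t$ be in~$I$. Each $X\in\cH(A_{j-1}(t))$ splits on
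$A_{j-1}(t-\Delta)$ as $X=W+P$, where
\[
W\in\cH(A_j(t-\Delta)),\quad P\in\cH(E_j(t-\Delta)),\quad
\|W\|+\|P\|\leq C\Delta^{-n}\|X\|,
\]
and $P|_M$ is invariant under $b_j^{2\pi/q}$. The fields $W$ and $P$ are
complex linear in~$X$, and are real if $X$ is.
\end{la}
\begin{proof}
Let $\chi$ be a smooth function of $d_j^2$ which is $1$ near
$\{d_j\leq\delta_j/2\}$ and $0$ near $\{d_j\geq\delta_j\}$. We regard $X$ as a
map to~$\C^d$. Extended by zero, $(1-\chi)X$ is smooth on $A_j(t)$ and $\chi X$
is smooth on $D_j(t)$. Likewise, $X\bar\partial\chi$ is a smooth
$\bar\partial$-closed form on $\Omega:=A_j(t)\cup D_j(t)$.

We use H\"{o}rmander's estimate in the following form (see
\cite[Chapter~VIII, \S6]{Dem}). Let $(\Omega,\omega)$ be a Stein K\"{a}hler
manifold and $\psi$ a smooth function with
$i\partial\bar\partial\psi+{\rm Ric}(\omega)\geq\omega$. Then each
$\bar\partial$-closed $(0,1)$-form $f$ in $L^2(e^{-\psi})$ equals
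$\bar\partial v$ for some $v$ with $\|v\|\leq\|f\|$ in $L^2(e^{-\psi})$.
We take the metric induced by $\C^d$ and let $\psi$ be a large multiple of
$|z|^2$, chosen once for $U_{r_1}$. Let $v$ be the solution of
$\bar\partial v=X\bar\partial\chi$ of least norm, taken componentwise. It is
linear in~$X$, and is real if $X$ is. Then
\[
X^+:=D\Pi\big((1-\chi)X+v\big)\quad\mbox{and}\quad X^-:=D\Pi\big(\chi X-v\big)
\]
are holomorphic vector fields on $A_j(t)$ and $D_j(t)$, respectively, with
$X=X^++X^-$. Their $L^2$-norms are at most $C\|X\|$. By the mean value
inequality, they are bounded by $C\Delta^{-n}\|X\|$ on $A_j(t-\Delta)$ and
$D_j(t-\Delta)$. Put
\[
P:=\sum_{l=0}^{q-1}(b_j^{2\pi l/q})^*X^-,\qquad
W:=X^+-\sum_{l=1}^{q-1}(b_j^{2\pi l/q})^*X^-.
\]
The field $P$ is defined on $E_j(t-\Delta)$, and $W$ is defined on
$A_j(t-\Delta)$ by~\ref{domains}\,(ii).
\end{proof}

\begin{la}\label{newton}
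Let $t'<t$ be in~$I$. There is a holomorphic map $\Psi_j$ from a
$0$-neighbourhood in $\cH(A_{j-1}(t))$ to $\cH(A_j(t'))$ with $\Psi_j(0)=0$
and the following property. If $X$ is real, then so is $\Psi_j(X)$, and
\[
e(X)=e(\Psi_j(X))\circ k_j[R^{\pi/q},u]k_j^{-1}\quad\mbox{on $M$,}
\]
where $u\in G$ commutes with $R^{2\pi/q}$ and, for $X\neq0$,
$k_ju^{-1}k_j^{-1}\in B_{r/2}(C\|X\|)$. For $X=0$, we have $u=\id$.
\end{la}
\begin{proof}
Choose $t'<t''<t_\infty<t$ and put $t_i:=t_\infty+2^{-i}(t-t_\infty)$.
Starting with $X_0:=X$, we construct $X_i\in\cH(A_{j-1}(t_i))$. Split
$X_i=W_i+P_i$ by Lemma~\ref{linear}, at the level $(t_i+t_{i+1})/2$. Then
$\|W_i\|+\|P_i\|\leq C2^{ni}\|X_i\|$. Define $X_{i+1}$ on $A_{j-1}(t_{i+1})$ by
\[
e(X_{i+1})=\exp(-W_i)\circ e(X_i)\circ\exp(-P_i).
\]
By Lemma~\ref{calc}, this is possible while $2^{(n+1)i}\|X_i\|$ is below a
fixed constant. The linear terms cancel, so
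$\|X_{i+1}\|\leq C2^{(2n+1)i}\|X_i\|^2$. If $\|X\|$ is small, induction shows
that the construction never stops and that
\[
\|X_i\|\leq2^{-(2n+1)i}\|X\|,\qquad\|W_i\|+\|P_i\|\leq C2^{-i}\|X\|.
\]
By Lemma~\ref{infprod}, the limits
\[
w:=\lim_i\,\exp(W_0)\circ\cdots\circ\exp(W_i),\qquad
v:=\lim_i\,\exp(P_i)\circ\cdots\circ\exp(P_0)
\]
exist on $A_j(t'')$ and $E_j(t'')$, respectively, and are within $C\|X\|$ of
the identity. The convergence is uniform in~$X$, so $w$ and $v$ depend
holomorphically on~$X$.

Let $a:=b_j^{\pi/q}$. By (\ref{inE}), the map $ava^{-1}$ is defined and close
to the identity on $A_j(t'')$. We can therefore define $\Psi_j(X)$ by
$e(\Psi_j(X))=w\circ ava^{-1}$ on $A_j(t')$.

If $X$ is real, then so are all of these maps. On $M$, we then have
$e(X)=wv$, and $v$ commutes with~$a^2$. Hence
$e(X)=e(\Psi_j(X))\circ[a,v^{-1}]$. Take $u:=k_j^{-1}v^{-1}k_j$, and note that
$U_{r/2}\sub E_j(t'')$.
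\end{proof}

\section{Proof of Theorem~D}\label{secD}
Choose $\delta$ so small that $B:=B_{r_1}(\delta)$ is relatively compact in $G$
and the inverses of its elements extend to maps $U_{r_1/2}\to U_{r_1}$. The
next lemma will take care of a finite-dimensional cokernel.

\begin{la}\label{dense}
Let $Z\neq0$ be a real holomorphic vector field on $M^*$ and let
$r<r'<r_1/2$. Then the closed complex span of $\{h_*Z\colon h\in B\}$ in
$\cH(U_r)$ contains the restriction of every $X\in\cH(U_{r'})$.
\end{la}
\begin{proof}
Let $\cv$ be the Lie algebra of holomorphic vector fields on~$M^*$. It is
spanned by its real elements. If $Y_1,\ldots,Y_l\in\cv$ are real, then
$h:=\exp(t_1Y_1)\cdots\exp(t_lY_l)$ lies in $B$ for small real $t_i$. The mixed
derivative of $h_*Z$ at $t=0$ is $\pm[Y_1,[\ldots,[Y_l,Z]\ldots]]$. So the
closed span contains the ideal $\ch$ of $\cv$ generated by~$Z$.

Let $J$ be the ideal of holomorphic functions $f$ on $M^*$ with
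$f\cv\sub\ch$. Choose $f$ with $Z(f)\neq0$. Both $Y:=Z(f)Z=[Z,fZ]$ and
$fY=\frac12[Z,f^2Z]$ lie in~$\ch$. By Lemma~\ref{alg}, $J$ contains
$Z(f)^4\neq0$. Moreover, $J$ is stable under differentiation along every
$Y\in\cv$, since
\begin{equation}\label{stable}
Y(f)X=[Y,fX]-f[Y,X].
\end{equation}
As $\cv$ spans each tangent space and $M^*$ is connected, $J$ has no common
zero. Pick finitely many $f_i\in J$ without a common zero in $\wb{U_{r'}}$.
Cartan's Theorem~B gives holomorphic functions $g_i$ on $U_{r'}$ with
$\sum_if_ig_i=1$. Approximate $g_iX$ by polynomial maps, uniformly on~$U_r$,
and apply $D\Pi$ to obtain fields $X_i\in\cv$. Then $\sum_if_iX_i\in\ch$
approximates~$X$.
\end{proof}
{\bf Proof of Theorem~D.}
By \ref{topo}\,(b), there is $r<r_2$ such that $g_i=e(Y_i)$ for large~$i$,
with $Y_i\to0$ in $\cH(U_r)_\R$. Put $Q:=Q_0\cup\wb B$. By \ref{topo}\,(d),
there is $s<r$ such that conjugation by the elements of $Q_0^{-1}$ takes
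$r/2$-null sequences to $s$-null sequences. Put $U:=U_{s/2}$.

Now let $q$ be given. Apply Lemma~\ref{newton} for $j=1,\ldots,m$ in turn,
with levels decreasing from $r^2$ to $r^2-\mu$. By \ref{domains}\,(iii), the
composition of the $\Psi_j$ gives a holomorphic map $\Psi$ from a
$0$-neighbourhood in $\cH(U_r)$ to $\cH(U_{r'})$, for some
$r'\in\,]r,r_1/2[$. For real~$X$, we have
\begin{equation}\label{word}
e(\Psi(X))^{-1}\circ e(X)=c_m\cdots c_1\quad\mbox{on $M$,}\qquad
c_j=k_j[R^{\pi/q},u_j(X)]k_j^{-1}.
\end{equation}
Here $u_j(X)$ commutes with $R^{2\pi/q}$, and $(u_j(X_i))_i$ is $s$-null
whenever $X_i\to0$.

Because $r'>r$, Lemma~\ref{calc} shows that the left-hand side of (\ref{word})
is defined on all of~$U_r$. It equals $e(F(X))$ for a holomorphic map $F$ with
values in $\cH(U_r)$. We have $F'(0)=\id-T$, where $T$ is $\Psi'(0)$ followed
by restriction to~$U_r$. By Montel's theorem, $T$ is compact. So $F'(0)$ is a
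Fredholm operator.

Let $x_1$ be a point with free orbit. Choose a real polynomial $f_0$ with
$f_0(x_1)=1$ which vanishes at $R^{\pi l/q}x_1$ for $0<l<2q$. Let $V$ be the
generator of $(R^\theta)$, and put
\[
Z:=\sum_{l=0}^{2q-1}(-1)^l(f_0\circ R^{\pi l/q})\,V.
\]
Then $Z\neq0$ and $(R^{\pi/q})_*Z=-Z$. Thus the flow of $Z$ commutes with
$R^{2\pi/q}$, and
\begin{equation}\label{curve}
\exp(t\,h_*Z)=h\,[R^{\pi/q},\exp(-tZ/2)]\,h^{-1}\quad\mbox{for $h\in B$.}
\end{equation}
Suppose that a continuous linear functional $\lambda$ on $\cH(U_r)$ vanishes
on the range of $F'(0)$ and on all $h_*Z$. Then $\lambda(X)=\lambda(TX)=0$ for
all~$X$, by Lemma~\ref{dense}. Hence there are $h_1,\ldots,h_l\in B$ such that
the fields $Z_i:=(h_i)_*Z$ span a complement of that range. Define $\Phi$ near
$0\in\C^l\times\cH(U_r)$ by
\[
e(\Phi(t,X))=\exp(t_1Z_1)\circ\cdots\circ\exp(t_lZ_l)\circ e(F(X)).
\]
By Lemma~\ref{calc}, $\Phi$ is a holomorphic map to $\cH(U_r)$. Its derivative
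at $0$ is a surjective Fredholm operator. The same is true of the derivative
of its restriction to the real subspaces. By the submersion theorem in Banach
spaces, $Y_i=\Phi(t^{(i)},X_i)$ for large~$i$, with real
$(t^{(i)},X_i)\to0$. Formulas (\ref{word}) and (\ref{curve}) now give the
required factorization, with $l+m$ factors. $\,\square$

\section{Proofs for Theorems~B and~C}\label{secBC}
Let $a_\nu:=R^{2\pi/2^\nu}$ for $\nu\geq0$, and let $C_\nu(s,\ve)$ be the set
of elements of $B_s(\ve)$ which commute with~$a_\nu$.

\begin{numba}\label{tails}
Given $s<r_1$, put $\ve_\nu:=2^{-\nu}\ve_0$ with $\ve_0>0$ small. For any
choice of $u_\nu\in C_\nu(s,\ve_\nu)$, the products
$t_\nu:=u_\nu u_{\nu+1}\cdots$ converge on $U_{s/2}$, by Lemma~\ref{infprod}.
By \ref{topo}\,(c), they lie in a compact set $T_s\sub G$ which is independent
of all choices. As $a_\nu$ is a power of each later rotation $a_{\nu'}$, it
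commutes with~$t_\nu$.
\end{numba}
{\bf Proof of Theorem~C.}
Suppose that $\ell$ is unbounded on a compact set. Passing to a convergent
sequence and translating, we find $g_i\to\id$ with $\ell(g_i)\to\infty$. Let
$U$ be as in Theorem~D and choose $s$ with $U_s\sub U$.

We claim that, for some~$\nu$, the function $u\mto\ell([a_{\nu+1},u])$ is
bounded on $C_\nu(s,\ve_\nu)$. Otherwise we can choose
$u_\nu\in C_\nu(s,\ve_\nu)$ recursively such that
\[
\ell([a_{\nu+1},u_\nu])>\nu+2\ell(a_{\nu+1})+2\ell(p_\nu),\qquad
p_\nu:=u_0\cdots u_{\nu-1}.
\]
But $p_\nu^{-1}t_0=u_\nu t_{\nu+1}$, and so
$[a_{\nu+1},u_\nu]=[a_{\nu+1},p_\nu^{-1}t_0]$. This gives $2\ell(t_0)>\nu$ for
every~$\nu$, which is absurd.

Apply Theorem~D with $q:=2^\nu$, for $\nu$ as in the claim. For large~$i$, all
$u_{ij}$ lie in $C_\nu(s,\ve_\nu)$. The number of factors and the elements
$k_j$ do not depend on~$i$. Hence $\ell(g_i)$ is bounded, a
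contradiction. $\,\square$\\[3mm]
{\bf Proof of Theorem~B.}
Let $\rho\colon G\to H$ be a homomorphism, with $H$ $\sigma$-compact. Then $H$
is covered by countably many translates of any identity neighbourhood.
By Guran's theorem \cite[Theorem~3.4.23]{AaT}, a group with this property
embeds topologically in a product of second countable groups. Projecting to
the factors, we may assume that $H$ is both $\sigma$-compact and second
countable, hence metrizable.\\[1.5mm]
\emph{Step 1: The map $\rho$ takes compact sets to relatively compact sets.}
Write $H$ as an ascending union of symmetric compact sets $H_i$, $i\geq1$,
with $H_iH_i\sub H_{i+1}$. Then $\ell(g):=\min\{i\colon\rho(g)\in H_i\}$ is a
length function, and Theorem~C applies.\\[1.5mm]
\emph{Step 2: For each $s<r_1$ and each identity neighbourhood $W\sub H$,
there is $\nu$ such that $\rho([a_{\nu+1},u])\in W$ for all
$u\in C_\nu(s,\ve_\nu)$.}
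By Step~1, there is an identity neighbourhood $W_1$ such that
\[
\rho(t)\,[\rho(R^\theta),w]\,\rho(t)^{-1}\in W
\quad\mbox{for all $t\in T_s$, $\theta\in\T$ and $w\in W_1^{-1}W_1$.}
\]
Suppose that, for each~$\nu$, some $u_\nu\in C_\nu(s,\ve_\nu)$ satisfies
$\rho([a_{\nu+1},u_\nu])\notin W$. For each sequence $\xi$ of zeros and ones,
put $h_\xi:=u_0^{\xi_0}u_1^{\xi_1}\cdots$. There are uncountably many~$\xi$, so
some left translate of $W_1$ contains $\rho(h_\xi)$ and $\rho(h_{\xi'})$ with
$\xi\neq\xi'$. Let $\nu$ be the first index where they differ, say $\xi_\nu=0$
and $\xi'_\nu=1$. Then $h_\xi^{-1}h_{\xi'}=t^{-1}u_\nu t'$, where
$t,t'\in T_s$ commute with $a_{\nu+1}$. Hence
\[
[a_{\nu+1},u_\nu]=t\,[a_{\nu+1},h_\xi^{-1}h_{\xi'}]\,t^{-1}
\]
is mapped into~$W$, a contradiction.\\[1.5mm]
\emph{Step 3: Continuity.}
As $G$ is sequential, it suffices by Step~1 to prove the following: if
$g_i\to\id$ and $\rho(g_i)\to h$, then $h=1$. Take $U$ and $Q$ from Theorem~D,
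and choose $s$ with $U_s\sub U$. Choose $t$ as in \ref{topo}\,(d), so small
that $(g_i)$ is $t$-null. Consider the limits of all convergent sequences
$\rho(f_i)$ with $(f_i)$ $t$-null. They form a subgroup of~$H$. Its closure $S$
is compact, by Step~1 and \ref{topo}\,(c), and $h\in S$.

Let $\kappa$ be a continuous finite-dimensional unitary representation of~$S$.
Choose an identity neighbourhood $W'\sub H$ with $\|\kappa(x)-1\|<1$ for
$x\in S\cap W'$. By Step~1, there is a closed identity neighbourhood $W$ with
$\rho(k)WW\rho(k)^{-1}\sub W'$ for all $k\in Q$. Apply Step~2 to $s/2$ and $W$
to obtain~$\nu$, and put $a:=a_{\nu+1}$. Theorem~D with $q:=2^\nu$ gives
\[
g_i=\prod_{j=1}^mk_jc_{ij}k_j^{-1},\qquad c_{ij}=[a,u_{ij}].
\]
Each sequence $(c_{ij})_i$ is $s$-null. After passing to a subsequence,
$\rho(c_{ij})$ converges to some $x_j\in W$.

Since $u_{ij}$ commutes with $a^2=a_\nu$, so does $c_{ij}$, and
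$ac_{ij}a^{-1}=c_{ij}^{-1}$. Therefore
\[
c_{ij}^{2l}=[a,c_{ij}^{-l}]\quad\mbox{for all $l\in\Z$.}
\]
For fixed $l$ and large~$i$, we have $c_{ij}^{-l}\in C_\nu(s/2,\ve_\nu)$. It
follows that $x_j^{2l}\in W$, so all powers of $x_j$ lie in $WW$. Thus all
powers of $y_j:=\rho(k_j)x_j\rho(k_j)^{-1}\in S$ lie in~$W'$. This forces each
eigenvalue of $\kappa(y_j)$ to be~$1$, so $\kappa(y_j)=1$. As
$h=y_1\cdots y_m$, we get $\kappa(h)=1$. Since $\kappa$ was arbitrary, $h=1$ by
the Peter--Weyl theorem. $\,\square$

\section{Proof of Theorem~A}
We use the following part of \cite[Theorem~A]{Glo}.

\begin{numba}\label{flows}
Each $\gamma\in L^1([0,1],\cg)$ has a flow consisting of analytic
diffeomorphisms of~$M$. Its time-one map is a continuous function
$L^1([0,1],\cg)\to G$.
\end{numba}
For $x\in M$, let $\cg_x:=\{X\in\cg\colon X(x)=0\}$. The next proposition does
not need a circle action.

\begin{prop}\label{stab}
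Let $G$ act continuously on a topological manifold $N'$ of finite dimension,
not necessarily compact. Let $H$ be the stabilizer of $y\in N'$, and put
$\ch_y:=\{X\in\cg\colon\exp(\R X)\sub H\}$.
\begin{itemize}
\item[\rm(a)]
$\ch_y$ is a Lie subalgebra of codimension at most $\dim N'$. If
$X_1,\ldots,X_k$ are linearly independent modulo $\ch_y$, then
$\xi\mto\exp(\xi_1X_1)\cdots\exp(\xi_kX_k).y$ is injective near $0\in\R^k$.
\item[\rm(b)]
If $H\neq G$, then $\ch_y\sub\cg_x$ for some $x\in M$. In particular,
$\dim M\leq\dim N'$.
\end{itemize}
\end{prop}
\begin{proof}
(a) Write $\ch:=\ch_y$. Let $f\colon\R^k\to G$ be smooth with $f(0)=\id$.
Suppose that $\xi_i\neq\xi_i'$ tend to $0$ and that
$g_i:=f(\xi_i')^{-1}f(\xi_i)\in H$. Put $\ve_i:=|\xi_i-\xi_i'|$ and assume that
$(\xi_i-\xi_i')/\ve_i\to v$. We claim that $X:=f'(0)v$ lies in~$\ch$.

Indeed, the path $\tau\mto f(\xi_i')^{-1}f(\xi_i'+\tau(\xi_i-\xi_i'))$ is the
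flow of a time-dependent field $\gamma_i$, and $\gamma_i/\ve_i\to X$ uniformly
on $[0,1]$. For $t>0$, let $l_i:=\lfloor t/\ve_i\rfloor$. Then $g_i^{l_i}$ is
the time-one map of $\tau\mto l_i\gamma_i(l_i\tau\bmod1)$. These fields
converge in $L^1$ to the constant $tX$. By~\ref{flows}, $\exp(tX)$ lies in the
closed subgroup~$H$, as claimed.

For $X,Y\in\ch$, the claim with $f(\xi)=\exp(\xi X)\exp(\xi Y)$ gives
$X+Y\in\ch$. So $\ch$ is a vector space, and it is closed by~\ref{flows}. It is
invariant under $H$, hence under the flows of its elements. It is therefore a
subalgebra. The claim also proves the injectivity statement. Invariance of
domain then gives $k\leq\dim N'$.\\[1.5mm]
(b) Each element of $G$ is the time-one map of a continuous time-dependent
field. Approximating this field by step functions and using~\ref{flows}, we see
that $\ch=\cg$ would imply $H=G$. Thus $\ch\neq\cg$.

Let $J$ be the ideal of analytic functions $f$ on $M$ with $f\cg\sub\ch$, and
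let $\Sigma$ be its zero set. If $\Sigma$ were empty, then $J$ would contain a
positive sum of squares, and hence~$1$. So $\Sigma\neq\emptyset$.

We show that $\Sigma$ is finite. The kernel
$\ch_1:=\{Y\in\ch\colon[Y,\cg]\sub\ch\}$ of the action of $\ch$ on $\cg/\ch$
has finite codimension $c$ in~$\cg$. So it has at most $c$ common zeros. If
$\Sigma$ were infinite, we could find $c+1$ points of $\Sigma$ and a field
$Y\in\ch_1$ which vanishes at none of them. The functions $f$ with
$fY\in\ch_1$ form a space of codimension at most~$c$. By Lemma~\ref{alg}, they
all satisfy $Y(f)=0$ at the chosen points. These are $c+1$ independent
conditions, a contradiction.

By (\ref{stable}), $J$ is stable under differentiation along each $Y\in\ch$.
By analyticity, the flow of $Y$ preserves~$\Sigma$. As $\Sigma$ is finite, $Y$
vanishes on it.
\end{proof}
{\bf Proof of Theorem~A.}
(a) The group $\Diff^\omega(N)$ is $\sigma$-compact by \ref{topo}\,(a), so
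Theorem~B covers $\alpha=\omega$. For finite~$\alpha$, Ascoli's theorem shows
that $\Diff^\alpha(N)$ lies in a $\sigma$-compact subset of
$\Diff^{\alpha-1}(N)$, where $\Diff^0(N)$ is the homeomorphism group. That
subset generates a $\sigma$-compact subgroup, and Theorem~B applies again. The
case $\alpha=\infty$ follows from the finite cases.\\[1.5mm]
(b) By (a), the action of $G$ on $N$ is continuous. Apply
Proposition~\ref{stab}\,(b) at a point which is not fixed.\\[1.5mm]
(c) We first exclude fixed points. Suppose that $G$ fixes $y\in N$. The
derivative at $y$ is a homomorphism $G\to\GL_n(\R)$, which is continuous by
Theorem~B. Apply Proposition~\ref{stab} to the resulting action on $\GL_n(\R)$
by left translations. The stabilizer of $1$ is normal, so its subalgebra is
invariant under~$G$. This subalgebra is non-zero and $G$ is transitive on~$M$,
so it has no common zero. By Proposition~\ref{stab}\,(b), the derivative at $y$
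is trivial.

A $C^1$-diffeomorphism of finite order can be linearized near a fixed point by
averaging. If its derivative there is the identity, it is therefore the
identity on the connected manifold~$N$. So $\ker\rho$ contains all rotations of
finite order, and by continuity the whole circle. If $V$ generates the circle,
then $g_*V\in\ch_{y'}$ for all $g\in G$ and $y'\in N$. These fields have no
common zero. By Proposition~\ref{stab}\,(b), $\rho$ is trivial, contrary to our
assumption.

Thus, for each $y\in N$, Proposition~\ref{stab} and a comparison of
codimensions give $\ch_y=\cg_x$ for a unique point $x=:\varpi(y)$. The map
$\varpi$ is equivariant. Choose $X_1,\ldots,X_n\in\cg$ which form a basis of
$T_xM$, and put $f(\xi):=\exp(\xi_1X_1)\cdots\exp(\xi_nX_n)$. By
Proposition~\ref{stab}\,(a) and invariance of domain, $\xi\mto\rho(f(\xi))y$ is
a local homeomorphism at~$0$. Its composition with $\varpi$ is the local
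analytic diffeomorphism $\xi\mto f(\xi)x$. Hence $\varpi$ is a local
homeomorphism between compact connected manifolds, that is, a finite covering.
Also, all orbits are open, so $G$ is transitive on~$N$.

A continuous action of a finite-dimensional Lie group by
$C^\alpha$-diffeomorphisms is jointly of class~$C^\alpha$, also for
$\alpha=\omega$ (Bochner and Montgomery; see \cite[Chapter~V]{MaZ}). Applied to
the flows $t\mto\rho(\exp(tX_i))$, this shows that the local inverses of
$\varpi$ are~$C^\alpha$. By Sard's theorem, one of them has an invertible
derivative at some point. By equivariance and transitivity, all of them have
invertible derivatives everywhere. $\,\square$

\end{document}
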